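\documentclass[a4paper,10pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\C}{\mathbb C}
\newcommand{\N}{\mathbb N}
\newcommand{\R}{\mathbb R}
\newcommand{\PP}{\mathbb P}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cF}{\mathcal F}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cK}{\mathcal K}
\newcommand{\cO}{\mathcal O}
\newcommand{\cR}{\mathcal R}
\newcommand{\cV}{\mathcal V}
\newcommand{\su}{\mathsf u}
\newcommand{\Ou}{\cO^{\su}}
\newcommand{\Cu}{\C^{\su}}
\newcommand{\Db}{\mathsf D^b}
\newcommand{\sh}{\mathsf s}
\newcommand{\rhom}{R\mathcal{H}om}
\newcommand{\Lotimes}{\otimes^{L}}
\DeclareMathOperator{\DR}{DR}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Enh}{Enh}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Ker}{Ker}
\newcommand{\op}{\mathrm{op}}
\newcommand{\coh}{\mathrm{coh}}
\newcommand{\hol}{\mathrm{hol}}

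\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{df}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}

\begin{document}

\title{Riemann--Hilbert correspondence for arbitrary $D$-modules}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
D'Agnolo and Kashiwara embedded holonomic $D$-modules into enhanced
ind-sheaves, and Mochizuki described the image by a curve test. For a
general coherent module on a complex manifold, the reconstruction theorem
of Prosmans and Schneiders recovers only the associated module over the
operators of infinite order.

We remove holonomicity, and every other finiteness condition, from the
embedding theorem. To a complex manifold we attach a site which depends
only on its Lipschitz structure. We prove that the tempered de Rham
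functor embeds the bounded derived category of all $D$-modules fully
faithfully into the derived category of modules over the sheaf of tempered
locally constant functions on this site. The same holds for $D$-modules
with parameters and for quasi-coherent algebraic $D$-modules. On coherent
modules, the enhanced de Rham functor factors through this embedding.
\end{abstract}

\section{Introduction}

\subsection{Main result}

Let $X$ be a complex manifold. The theorem of Kashiwara and Mebkhout
\cite{K84,Me} identifies regular holonomic $\cD_X$-modules with objects of
topology. D'Agnolo and Kashiwara \cite{DK} dispensed with regularity. Their
functor $\DR^{\mathsf E}$, with values in enhanced ind-sheaves, is fully
faithful on holonomic complexes. Mochizuki \cite{Mo-curve} then showed that
an $\R$-constructible enhanced ind-sheaf lies in the image exactly when its
pull back to every holomorphic disc does. (See \cite{Ito,Ku} for other
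descriptions.) In the irregular case, these results rest on the structure
theory of meromorphic flat bundles \cite{Ke,Mo-wild}, and so on
holonomicity.

Less is known about general systems of linear partial differential
equations. Prosmans and Schneiders \cite{PS} recover
$\cD_X^{\infty}\otimes_{\cD_X}M$ from the holomorphic solution complex of a
coherent module $M$, equipped with its topology. The passage to infinite
order loses information: it does not distinguish a holonomic module from
its regularization \cite{KK}. The question remains whether $M$ itself is
determined by an object of a sheaf theory whose definition involves neither
differential operators nor the complex structure.

We answer this question for all $\cD_X$-modules. The idea is to evaluate
the tempered de Rham complex of Kashiwara and Schapira \cite{KS-ind} on
\emph{countable disjoint unions} of open sets, with estimates which are
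uniform over the components. We consider families $T=(\delta_s)$ of
uniformly Lipschitz functions $X\to[0,1/2]$ with supports in a common
compact set. Such a family defines the manifold
$|T|=\coprod_s\{\delta_s>0\}$ with a function $\delta_T$ on it. With
coverings given by an inequality of \L ojasiewicz type, these families form
a site $X_{\su}$, equipped with a morphism of topoi
$\alpha:X_{\su}\to X$. It carries the sheaves
\begin{align*}
 \Cu(T)&=\bigl\{f\text{ locally constant on }|T|\,\big|\,
   |f|\le\delta_T^{-N}\text{ for some }N\bigr\},\\
 \Ou(T)&=\bigl\{f\text{ holomorphic on }|T|\,\big|\,
   |f|\le\delta_T^{-N}\text{ for some }N\bigr\}.
\end{align*}
For a complex $M$ of right $\cD_X$-modules, we set
$\DR^{\su}(M):=\alpha^{-1}M\Lotimes_{\alpha^{-1}\cD_X}\Ou$.

\begin{thm}[Theorem \ref{thm:main}]
\label{thm:intro1}
The functor $\DR^{\su}:\Db(\cD_X^{\op})\to\Db(\Cu)$ is fully faithful.
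For every $M\in\Db(\cD_X^{\op})$, there is a natural isomorphism
\[
 M\simeq R\alpha_*\rhom_{\Cu}\bigl(\Ou,\DR^{\su}(M)\bigr).
\]
\end{thm}

The modules are not assumed to be coherent. The target is an ordinary
derived category of sheaves of modules, with no topology on the
coefficients and no additional variable. It depends only on the Lipschitz
structure of $X$. For $M=\cD_X$, the theorem says that the $\Cu$-linear
endomorphisms of $\Ou$ are the differential operators of finite order, and
that the higher self-extensions vanish locally on $X$.

We prove the theorem for relative $\cD$-modules along any submersion
$X\to S$. It therefore applies to families of irregular equations,
including confluent ones, whereas the relative correspondence of
\cite{FMS} concerns regular holonomic modules. We also obtain a version for
algebraic $\cD$-modules (Corollary \ref{cor:alg}).

The rank one connection on a disc with flat section $e^{a/x}$ shows the
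role of disjoint unions. On the subanalytic site, the tempered solution
complexes for $a=1$ and $a=2$ are isomorphic (see \cite[\S1]{DK}). On the
family of discs $\{|x-x_s|<|x_s|^3\}$ with $x_s\to0$, the tempered flat
sections are the sequences $(c_se^{a/x})$ such that
$|c_se^{a/x_s}|\le|x_s|^{-N}$ for some $N$. These conditions on $(c_s)$
determine $a$.

\subsection{Holonomic $\cD$-modules and enhanced ind-sheaves}

We say that $G\in\Db(\Cu)$ is \emph{$\Ou$-perfect} if, locally on $X$, it
is obtained from $\Ou$ by finitely many shifts, cones and direct summands.
The morphisms and the gluing are only required to be $\Cu$-linear.

\begin{thm}[Corollary \ref{cor:coh}, Theorem \ref{thm:compare},
Corollary \ref{cor:hol}]
\label{thm:intro2}
The following holds.
\begin{itemize}
\item $\DR^{\su}$ is an equivalence between $\Db_{\coh}(\cD_X^{\op})$ and
the category of $\Ou$-perfect complexes.
\item There is a functor $\Enh$ from $\Ou$-perfect complexes to enhanced
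ind-sheaves such that $\Enh\circ\DR^{\su}\simeq\DR^{\mathsf E}$.
\item The holonomic complexes correspond to those $G$ for which
$R\alpha_*G$ is $\R$-constructible. On such objects, $\Enh$ is an
equivalence onto the category defined by the curve test of
{\rm\cite{Mo-curve}}.
\end{itemize}
\end{thm}

Thus, on holonomic complexes, $\DR^{\su}$ carries exactly the information
of $\DR^{\mathsf E}$. The last item uses \cite{DK} and \cite{Mo-curve},
which we do not reprove. Theorem \ref{thm:intro1} uses neither the
structure theory of flat bundles nor resolution of singularities. Our
description of the image refers to the object $\Ou$; we do not give one
which avoids it.

\begin{rem}
Scholze's isomorphism between the analytic de Rham stack and the Betti
stack \cite{Sch} is, like \cite{PS}, a statement about operators of
infinite order. In $p$-adic geometry, Wiersig \cite{Wi} recently proved
that a solution functor with values in modules over a period sheaf is
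fully faithful on good filtered complexes of coherent $\cD$-modules.
\end{rem}

\subsection{Jets and bounded sequences}

The main task is to compute $\Ext^q_{\Cu}(\Ou,\Ou)$. Let $\cJ$ be the sheaf
of functions $g(x,y)$ which are holomorphic and tempered on a region
$\|y-x\|<\delta_T(x)^N$. We first show that $\Cu$-linear extension groups
of $\Ou$ agree with $\Ou$-linear extension groups of $\cJ$. We then exhaust
$\cJ$ by the series converging on $\|y-x\|<2^{-k}$. All the scales $k$ form
a single object of $X_{\su}$. Hence an operator
$\sum b_\nu\partial^\nu/\nu!$ must satisfy
$|b_\nu|\le C2^{k(N-|\nu|)}$ with $N$ independent of $k$, and it has finite
order. The same estimate kills the higher cohomology.

The difficulty is that our morphisms are merely linear, so that they need
not respect infinite sums in the derived sense. We have to compare the
sheaf of bounded sequences with the free module on its basis vectors. In
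Proposition \ref{prop:key}, we show that multiplication by $2^{-j}$ on the
$j$-th entry kills the difference between their extension groups. Shrinking
the radius of a power series supplies this factor.

Several ingredients have antecedents. Describing operators as linear forms
on jets is Grothendieck's method, and it also underlies \cite{Sch}. The
covering condition is modelled on the \L ojasiewicz inequality as used in
\cite{KS-ind,GS}. Encoding boundedness by countable sets with finite
coverings is the idea of Lawvere's bornological topos. The completeness
condition in Definition \ref{df:complete} is adapted from the gaseous
modules of Clausen and Scholze \cite{CS}.

\part{Preliminaries}

\section{The uniformly tempered site}

In \S\ref{ss:def}, we define the site and the de Rham functor. In
\S\ref{ss:whitney}, we construct coverings by polydiscs. In
\S\ref{ss:coh}, we use them to compute some cohomology groups.

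\subsection{Definitions}
\label{ss:def}

Let $X$ be a complex manifold of dimension $d$, with a Riemannian metric.
We set $\N=\{0,1,2,\ldots\}$.

\begin{df}
A \emph{test object} is a countable family $T=(\delta_s)_{s\in A}$ of
functions $X\to[0,1/2]$ which have a common Lipschitz constant and vanish
outside a common compact set. We set $|T|:=\coprod_s\{\delta_s>0\}$, and
$\delta_T$ denotes the function on $|T|$ given by the $\delta_s$.

A morphism $(\delta'_t)_{t\in A'}\to(\delta_s)_{s\in A}$ is a map
$a:A'\to A$ such that $(\delta'_t)^N\le\delta_{a(t)}$ for some $N$ and all
$t$. A finite family $(T_i\to T)$ is a \emph{covering} if there is $N$ such
that every $z\in|T|$ has a preimage $z'$ in some $|T_i|$ with
$\delta_{T_i}(z')\ge\delta_T(z)^N$.
\end{df}

Since $\delta_T\le1/2$, multiplicative constants can be absorbed into
powers of $\delta_T$. We do so without mention.

Products and fibre products are obtained by taking those of the index sets
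and the minimum of the functions. Coverings are stable under base change
and composition. We thus obtain a site $X_{\su}$, which is independent of
the metric. Sheaves take finite disjoint unions of families to products. We
do not distinguish a test object from its associated sheaf. Because all
coverings are finite, $H^q(T,\cdot)$ commutes with filtered colimits, and
the topos has enough points by Deligne's theorem
\cite[Exp.~VI, \S5 and \S9]{SGA4}.

For a countable set $I$, let $T\times I$ be the family
$(\delta_s)_{(s,i)\in A\times I}$. For a relatively compact open set $U$,
let $[U]$ be the family with the single member
$\delta_U:=\min\{1/2,\dist(\cdot,X\setminus U)\}$.

For an open set $V\subset X$, let $\alpha^{-1}(V)$ be the subsheaf of the
final sheaf which has a section over $T$ if and only if the image of $|T|$
is relatively compact in $V$. This assignment preserves finite
intersections. It also preserves unions. Indeed, if the image of $|T|$ is
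relatively compact in $\bigcup V_i$, it is so in a finite union of open
sets $U_i\Subset V_i$, and then the $T\times[U_i]$ cover $T$. Hence we
obtain a morphism of topoi $\alpha:X_{\su}\to X$, whose restriction over
$V$ is $V_{\su}\to V$. Since
$\alpha^{-1}(U)\subset[U]\subset\alpha^{-1}(V)$ for $U\Subset V$, we have
\begin{equation}
\label{eq:stalk}
 (R^q\alpha_*G)_z=\varinjlim_{U\ni z}H^q([U],G).
\end{equation}

Let $\cC(T)$ be the ring of $C^\infty$-functions $f$ on $|T|$ such that,
for each differential operator $P$ on $X$ with $C^\infty$-coefficients,
$|Pf|\le\delta_T^{-N}$ holds for some $N$. This defines a sheaf $\cC$. By
the Cauchy inequalities, the sheaves $\Cu\subset\Ou$ of the introduction
are subsheaves of $\cC$. The ring $\alpha^{-1}\cD_X$ acts on $\cC$ and on
$\Ou$.

Let $X\to S$ be a holomorphic submersion with fibres of dimension $n$. Set
$\cD:=\cD_{X/S}$. Let $\cR\subset\Ou$ be the subring of functions which are
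locally constant along the fibres. If $S$ is a point, then $\cD=\cD_X$ and
$\cR=\Cu$. The action of $\cD$ on $\Ou$ is $\cR$-linear. From now on, we
omit $\alpha^{-1}$ in tensor products. We have the adjoint pair
\[
 \DR^{\su}(M):=M\Lotimes_{\cD}\Ou,\qquad
 \Upsilon(G):=R\alpha_*\rhom_{\cR}(\Ou,G)
\]
between the derived categories of right $\cD$-modules and of
$\cR$-modules. Both functors commute with restriction to open subsets of
$X$.

\subsection{Whitney coverings}
\label{ss:whitney}

From here to the end of \S\ref{s:ext}, we assume that $X$ is open in
$\C^d$. We use the maximum norm $\|\cdot\|$, and $B(c,r)$ denotes the
polydisc $\{\|z-c\|<r\}$. We write $t_+=\max\{t,0\}$.

Let $T=(\delta_s)$ be a test object. For large $N$, the functions
$\rho_s:=\delta_s^N$ are $\frac1{100}$-Lipschitz. For each $s$, choose a
maximal set of points $c_j\in\{\delta_s>0\}$ such that the polydiscs
$B(c_j,\rho_s(c_j)/10)$ are disjoint. We set $s(j):=s$,
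$r_j:=\rho_s(c_j)$, $B_j:=B(c_j,r_j)$ and
\[
 W_N(T):=\bigl((r_j-\|z-c_j\|)_+\bigr)_j .
\]

\begin{lem}
\label{lem:whitney}
The following holds.
\begin{enumerate}
\item[\rm(i)] The polydiscs $B(c_j,r_j/4)$ with $s(j)=s$ cover
$\{\delta_s>0\}$. Each $B_j$ meets a bounded number of $B_{j'}$ with
$s(j')=s(j)$.
\item[\rm(ii)] Let $C,m>0$. If $N$ is large, then
$Cr_j\le\delta_{s(j)}(c_j)^m$, and
$\delta_{s(j)}/\delta_{s(j)}(c_j)\in[1/2,2]$ on $B(c_j,Cr_j)$.
\item[\rm(iii)] $W_N(T)\to T$ is a covering. For any covering $(T_i\to T)$,
it factors through $\coprod T_i$ if $N$ is large.
\end{enumerate}
\end{lem}

\begin{proof}
If $\delta_s(z)>0$, maximality gives $j$ with
$\|z-c_j\|<(\rho_s(z)+r_j)/10$. As
$\rho_s(z)\le r_j+\|z-c_j\|/100$, we obtain $\|z-c_j\|<r_j/4$. Polydiscs
$B_j$, $B_{j'}$ over $s$ which meet have comparable radii, so a comparison
of volumes completes (i). The claim (ii) follows from $\delta_s\le1/2$ and
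the Lipschitz bound.

On $B(c_j,r_j/4)$, the $j$-th function of $W_N(T)$ is at least
$\rho_{s(j)}/2$. Hence $W_N(T)\to T$ is a covering. Given a covering with
exponent $m$, choose for each $j$ a member $\delta'$ of it over $s(j)$ with
$\delta'(c_j)\ge\delta_{s(j)}(c_j)^m$. For large $N$, we have
$\delta'\ge r_j$ on $B_j$ by (ii). This gives the factorization.
\end{proof}

\begin{lem}
\label{lem:fine}
For any $\cC$-module $G$, we have $H^q(T,G)=0$ for $q>0$.
\end{lem}

\begin{proof}
It suffices to show that $G(T)\to G''(T)$ is onto for any epimorphism
$G\to G''$ of $\cC$-modules. A section $g''\in G''(T)$ lifts to a section
$g$ over some $W=W_N(T)$. By Lemma \ref{lem:whitney}(i), $W$ is a finite
disjoint union of subfamilies $W^{(i)}$, in each of which the polydiscs
over a given $s$ are disjoint. Then $W^{(i)}\to T$ is a monomorphism of
sheaves.

Rescaling a fixed bump function and normalizing, we obtain a partition of
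unity $(\chi_j)$ on $|T|$ with $\chi_j$ supported in $B(c_j,r_j/2)$, whose
derivatives of order $m$ are $O(r_j^{-m})$. Let $\chi^{(i)}\in\cC(T)$ be
the sum of the $\chi_j$ belonging to $W^{(i)}$. Let $Z^{(i)}$ be the test
object whose $s$-th member is the minimum of $\delta_s$ and the distance to
the union of the $B(c_j,r_j/2)$ belonging to $W^{(i)}$ with $s(j)=s$.

The pair $W^{(i)},Z^{(i)}$ covers $T$. Indeed, on one of these
$B(c_j,3r_j/4)$, the function of $W^{(i)}$ is at least $\rho_s/8$. Outside
all of them, the above distance is at least $\rho_s/5$. Since $\chi^{(i)}$
vanishes on $Z^{(i)}$, the sections $\chi^{(i)}g$ over $W^{(i)}$ and $0$
over $Z^{(i)}$ glue to a section over $T$. The sum over $i$ lifts $g''$.
\end{proof}

We recall the Dolbeault lemma with estimates, which is obtained by iterated
Cauchy transforms \cite[\S2.3]{Ho}. For $q>0$, a $\bar\partial$-closed
$(0,q)$-form $\omega$ on $B(0,2)$ has a primitive on $B(0,1)$, each
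$C^m$-norm of which is bounded by a constant times some $C^{m'}$-norm of
$\omega$. Here $m'$ and the constant depend only on $m$ and $d$.

\begin{lem}
\label{lem:dolbeault}
The Dolbeault complex $\cC^{0,\bullet}$ with coefficients in $\cC$ is a
resolution of $\Ou$.
\end{lem}

\begin{proof}
Let $\omega$ be a closed form over $T$. Apply the above statement on each
$B(c_j,2r_j)$ after rescaling by $r_j$. By Lemma \ref{lem:whitney}(ii),
each derivative of the primitive is bounded by a power of $r_j^{-1}$,
uniformly in $j$. So the primitives form a section over $W_N(T)$.
\end{proof}

\subsection{Cohomology with coefficients in flat modules}
\label{ss:coh}

Let $L$ be an $\cO_X$-module. Unmarked tensor products with $L$ are over
$\cO_X$. By Lemma \ref{lem:fine}, the functor
$L\mapsto(L\otimes\cC)(T)$ is right exact, and it commutes with direct
sums. Every $L$ is the cokernel of a morphism between direct sums of
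sheaves $\cO_V$, where $\cO_V$ is the extension by zero of $\cO_X|_V$ from
an open set $V$. Moreover,
\begin{equation}
\label{eq:support}
 (\cO_V\otimes\cC)(T)=\bigl\{f\in\cC(T)\,\big|\,
 f\text{ vanishes outside a compact subset of }V\bigr\}.
\end{equation}
If $L$ is flat, then $L\otimes\cC^{0,\bullet}$ is a resolution of
$L\otimes\Ou$ which is acyclic on every test object.

Let $\sh:T\times\N\to T\times\N$ be induced by $i\mapsto i+1$.

\begin{df}
\label{df:complete}
A sheaf $\cV$ of $\C$-vector spaces on $X_{\su}$ is \emph{complete} if
$1-\sh^*/2$ is bijective on $H^q(T\times\N,\cV)$ for all $T$ and $q$.
\end{df}

\begin{lem}
\label{lem:complete}
If $L$ is flat, then $L\otimes\Ou$ is complete.
\end{lem}

\begin{proof}
On $\cC(T\times\N)$, the inverse of $1-\sh^*/2$ is
$(f_i)\mapsto(\sum_{j\ge0}2^{-j}f_{i+j})$. It preserves the subspaces
\eqref{eq:support}. Passing to direct sums and cokernels, we find that
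$1-\sh^*/2$ is bijective on $(L\otimes\cC)(T\times\N)$ for every $L$. If
$L$ is flat, we conclude by the Dolbeault resolution.
\end{proof}

Let $\epsilon=(\epsilon_a)$ be a countable family of numbers in $]0,1/2]$.
We set $U(\epsilon):=(\min\{\epsilon_a,\delta_U\})_a$ and
$\cO_z(\epsilon):=\varinjlim_{U\ni z}\Ou(U(\epsilon))$. An element of
$\cO_z(\epsilon)$ is represented by a family $(f_a)$ of holomorphic
functions on a common neighbourhood of $z$ such that
$|f_a|\le\epsilon_a^{-N}$ for some $N$.

\begin{lem}
\label{lem:germ}
If $L$ is flat, then $\varinjlim_{U\ni z}H^q(U(\epsilon),L\otimes\Ou)$ is
$L_z\otimes_{\cO_{X,z}}\cO_z(\epsilon)$ for $q=0$, and it vanishes for
$q>0$.
\end{lem}

\begin{proof}
Consider the natural map
\[
 L_z\otimes_{\cO_{X,z}}\varinjlim_U\cC(U(\epsilon))
 \longrightarrow\varinjlim_U\,(L\otimes\cC)(U(\epsilon)).
\]
For $L=\cO_V$, it is the identity if $z\in V$. If $z\notin V$, both sides
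vanish by \eqref{eq:support}. Both sides are right exact in $L$ and commute
with direct sums, so the map is always bijective. By the Dolbeault lemma
with estimates, $\varinjlim_U\cC^{0,\bullet}(U(\epsilon))$ is a resolution
of $\cO_z(\epsilon)$. The claim follows from the flatness of $L_z$.
\end{proof}

\section{Preliminaries for extension groups}

We prepare two tools for \S\ref{s:ext}. The first compares bounded
sequences with finite sums. The second resolves a sheaf which is an
increasing union of subsheaves indexed by a test object.

Let $\cA$ be $\cR$ or $\Ou$. We write $\Ext^q_{\cA}(T;\cdot,\cdot)$ for the
extension groups of $\cA$-modules on the site over $T$. For $\pi:T'\to T$,
the restriction $\pi^{-1}$ has an exact left adjoint $\pi_!$.

\subsection{Bounded sequences}

Let $E$ be an $\cA$-module over $T$, let $I$ be a countable set, and let
$\pi:T\times I\to T$ be the projection. We set
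\[
 E^I:=\pi_*\pi^{-1}E,\qquad E[I]:=\pi_!\pi^{-1}E .
\]
Thus $E^I(T')=E(T'\times I)$. In particular, $\cA^I(T')$ consists of the
families $(a_i)_{i\in I}$ in $\cA(T')$ with a common bound
$\delta_{T'}^{-N}$. A section of $E[I]$ is locally a finite sum of symbols
$m\otimes[i]$, where $m\in E(T')$ and $i$ is a map from the index set of
$T'$ to $I$. By adjunction,
\[
 \Ext^q_{\cA}(T;\cA[I],\cV)=H^q(T\times I,\cV).
\]

Let $1_i\in\Cu(T'\times I)$ be the characteristic function of the graph of
$i$. We define $E[I]\to E^I$ by $m\otimes[i]\mapsto1_im$. This morphism is
injective. Indeed, given $\sum_km_k\otimes[i_k]$, we may decompose the
index set into finitely many parts and collect terms so that the $i_k$ are
everywhere distinct. Pulling the image back by the graph of $i_k$ then
returns $m_k$. We regard $E[I]$ as a submodule of $E^I$.

For $I=\N^n$, let $u$ be the endomorphism of $E^I$ given by multiplication
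by $2^{-|\nu|}$ at $\nu\in I$. It preserves $E[I]$. For a group $H$ on
which $u^*$ acts, we set
$H[u^{-1}]:=\varinjlim(H\xrightarrow{u^*}H\xrightarrow{u^*}\cdots)$.

\begin{prop}
\label{prop:key}
Let $I=\N^n$, and let $\cV$ be a complete $\cA$-module. Then restriction
induces isomorphisms
\[
 \Ext^q_{\cA}(T;\cA^I,\cV)[u^{-1}]\simeq H^q(T\times I,\cV)[u^{-1}].
\]
\end{prop}

\begin{proof}
For any $E$, let $\sh$ act on $E[\N]$ by
$m\otimes[i]\mapsto m\otimes[i+1]$. We claim that
\begin{equation}
\label{eq:shift}
 1-\sh^*/2\ \text{ is bijective on }\ \Ext^q_{\cA}(T;E[\N],\cV).
\end{equation}
If $E=\pi_!\cA$ for some $\pi:T'\to T$, this is the completeness of $\cV$.
It follows for direct sums of such modules. Any $E$ has a left resolution
by such direct sums, and $E\mapsto E[\N]$ is exact. So \eqref{eq:shift}
follows from the spectral sequence of the resolution.

Next we consider one variable. Set $Q(E):=E^{\N}/E[\N]$. For a map $i$ from
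the index set of $T'$ to $\N$, define $\kappa_i\in\Cu(T'\times\N)$ by
\[
 \kappa_i(s,j):=
 \begin{cases}2^{\,i(s)-j}&(j\ge i(s)),\\0&(j<i(s)).\end{cases}
\]
These functions are bounded by $1$, and
$\kappa_i-\frac12\kappa_{i+1}=1_i$. Define
$v:(E^{\N})[\N]\to E^{\N}$ by $v(m\otimes[i])=\kappa_im$. It maps
$(E[\N])[\N]$ into $E[\N]$. Moreover,
\[
 v\bigl((1-\sh/2)(m\otimes[i])\bigr)=1_im=1_im_i\in E[\N],
\]
where $m_i\in E(T')$ is the pull back of $m$ by the graph of $i$. Hence $v$
induces
\[
 \bar v:Q(E)[\N]\to Q(E),\qquad \bar v\circ(1-\sh/2)=0 .
\]
By \eqref{eq:shift} for $Q(E)$, the morphism $\bar v$ induces zero on
$\Ext^q_{\cA}(T;\cdot,\cV)$. As $\kappa_0(s,j)=2^{-j}$, the endomorphism
$u$ of $Q(E)$ is $m\mapsto\bar v(m\otimes[0])$. So it also induces zero.

For general $n$, write $u=u_1\cdots u_n$, where $u_l$ is multiplication by
$2^{-\nu_l}$. The submodules $\Phi_l:=(\cA^{\N^l})[\N^{n-l}]$ form a
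filtration from $\Phi_0=\cA[I]$ to $\Phi_n=\cA^I$, which is stable under
all $u_l$. We have
\[
 \Phi_l/\Phi_{l-1}=Q\bigl(\cA^{\N^{l-1}}\bigr)[\N^{n-l}].
\]
Apply the exact functor $[\N^{n-l}]$ to $\bar v$. The preceding argument
then shows that $u_l$, and hence $u$, induces zero on the extension groups
of $\Phi_l/\Phi_{l-1}$. Therefore $(u^*)^n$ kills
$\Ext^q_{\cA}(T;\cA^I/\cA[I],\cV)$ for all $q$. The long exact sequence
gives the claim.
\end{proof}

\subsection{Directed unions}

Fix a relatively compact open set $U$. Let $\Lambda$ be a countable ordered
set. Let $\Lambda_0=(\epsilon_b)_{b\in\Lambda}$ be a test object such that
$\epsilon_b\le\delta_U$, and $\epsilon_{b'}\le\epsilon_b$ whenever
$b\le b'$. Let $\Lambda_m$ be the family $(\epsilon_{b_m})$ indexed by the
chains $b_0\le\cdots\le b_m$. These form a simplicial test object over
$[U]$. We denote the projections by $\pi_m:\Lambda_m\to[U]$ and the vertex
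maps by $v_i:\Lambda_m\to\Lambda_0$.

We say that $\Lambda$ is \emph{locally directed} if $\Lambda_0\to[U]$ is a
covering, and if the family $(\epsilon_{b''})$ indexed by the triples with
$b,b'\le b''$ covers $\Lambda_0\times\Lambda_0$.

Let $G$ be an $\cA$-module over $[U]$. A submodule
$F\subset\pi_0^{-1}G$ is \emph{increasing} if $v_0^{-1}F\subset v_1^{-1}F$
over $\Lambda_1$. Then the modules $B_m(F):=\pi_{m!}v_0^{-1}F$ form a
complex with the alternating sums of the face maps. Let $\bigcup F$ be the
image of $B_0(F)\to G$. Thus $\bigcup F=G$ holds if each section of $G$
over a test object $T$ lies in $F$ after the choice of a covering
$T'\to T$ and a morphism $T'\to\Lambda_0$.

\begin{lem}
\label{lem:bar}
If $\Lambda$ is locally directed, then $B_\bullet(F)$ is a resolution of
$\bigcup F$. Hence, for any $\cA$-module $\cV$, there is a first quadrant
spectral sequence
\[
 E_1^{m,q}=\Ext^q_{\cA}(\Lambda_m;v_0^{-1}F,\cV)\ \Longrightarrow\
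 \Ext^{m+q}_{\cA}\bigl([U];{\textstyle\bigcup F},\cV\bigr).
\]
\end{lem}

\begin{proof}
Let $\xi$ be a point of the topos over $[U]$. The morphism
$\Lambda_1\to\Lambda_0\times\Lambda_0$ is a monomorphism, and
$\Lambda_m=\Lambda_1\times_{\Lambda_0}\cdots\times_{\Lambda_0}\Lambda_1$.
So the stalk of $\Lambda_0$ at $\xi$ is an ordered set $\Lambda_\xi$, and
the stalk of $\Lambda_m$ is its set of chains. By assumption, $\Lambda_\xi$
is non-empty and directed.

Each $b\in\Lambda_\xi$ defines a point over $\Lambda_0$. The stalks $F_b$
at these points form an increasing family of submodules of $G_\xi$, with
union $(\bigcup F)_\xi$. The stalk of $B_m(F)$ is
$\bigoplus_{b_0\le\cdots\le b_m}F_{b_0}$. This is the standard complex
computing the derived colimit of $(F_b)$, and directed colimits are exact.
As there are enough points, we obtain the first claim. The second follows
by adjunction.
\end{proof}

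\part{$\cD$-modules and uniformly tempered sheaves}

\section{Extension groups of $\Ou$}
\label{s:ext}

This section contains the main computation. In \S\ref{ss:jets}, we replace
$\cR$-linear extensions of $\Ou$ by $\Ou$-linear extensions of a sheaf of
jets. In \S\ref{ss:scales} and \S\ref{ss:complex}, we reduce the latter to
an explicit complex and compute its cohomology.

\subsection{Statement}

We use coordinates $(x,w)\in\C^n\times\C^{d-n}$ in which the submersion is
$(x,w)\mapsto w$. We set $I:=\N^n$.

\begin{thm}
\label{thm:ext}
Let $L$ be a flat $\cO_X$-module. Then the morphism
\[
 L\otimes\cD\longrightarrow R\alpha_*\rhom_{\cR}(\Ou,L\otimes\Ou),\qquad
 l\otimes P\longmapsto(f\mapsto l\otimes Pf),
\]
is an isomorphism.
\end{thm}

We set $\cV:=L\otimes\Ou$. It is complete by Lemma \ref{lem:complete}. We
fix a relatively compact open set $U$.

\subsection{Jets}
\label{ss:jets}

Let $\cJ(T)$ be the set of series $g=\sum_{\nu\in I}g_\nu\,(y-x)^\nu$ with
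$g_\nu\in\Ou(T)$ such that
\[
 |g_\nu|\le\delta_T^{-N(1+|\nu|)}\qquad(\nu\in I)
\]
for some $N$. This defines a sheaf $\cJ$ of $\Ou$-modules. By the Cauchy
inequalities, the Taylor expansion
\[
 e(f):=f(y,w)=\sum_\nu\frac{\partial_x^\nu f}{\nu!}(y-x)^\nu
\]
defines a morphism $e:\Ou\to\cJ$. It is $\cR$-linear.

\begin{prop}
\label{prop:jets}
The map
$e^*:\Ext^q_{\Ou}([U];\cJ,\cV)\to\Ext^q_{\cR}([U];\Ou,\cV)$ is bijective.
\end{prop}

Let $\Lambda$ be the set of pairs $b=(c,r)$ with
$c\in\mathbb Q(\sqrt{-1})^n$ and $r\in\mathbb Q\cap{}]0,1/2]$. We define
\[
 (c,r)\le(c',r')\iff\|c-c'\|\le r-r',\qquad
 \epsilon_b:=\min\{\delta_U,(r-\|x-c\|)_+\}.
\]
Clearly $\Lambda_0$ covers $[U]$. Suppose that
$\eta:=\min\{\epsilon_b,\epsilon_{b'}\}$ is positive at a point $(x,w)$.
Choose $b''=(c'',r'')$ with $\|c''-x\|\le\eta/8$ and
$\eta/4\le r''\le\eta/2$. Then $b,b'\le b''$, and
$\epsilon_{b''}(x,w)\ge\eta/8$. So $\Lambda$ is locally directed.

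For $\lambda\in\{2,4,8,\ldots\}$, we define morphisms over $\Lambda_0$ by
\begin{align*}
 \phi_\lambda&:\cR^I\to\Ou,&
 (a_\nu)&\mapsto\sum_\nu a_\nu\Bigl(\frac{x-c}{\lambda r}\Bigr)^{\nu},\\
 \psi_\lambda&:(\Ou)^I\to\cJ,&
 (a_\nu)&\mapsto\sum_\nu a_\nu(x,w)\Bigl(\frac{y-c}{\lambda r}\Bigr)^{\nu}.
\end{align*}
They are well defined. Indeed, on a test object $T$ over $\Lambda_0$, we
have $\|x-c\|<r$ and $r\ge\delta_T^N$ for some $N$. The first series is
bounded by $2^n\sup_\nu|a_\nu|$. The second is bounded by
$4^n\sup_\nu|a_\nu|$ on $\|y-x\|\le r/2$, and the Cauchy inequalities
apply. We have
\begin{equation}
\label{eq:lambda}
 e\circ\phi_\lambda=\psi_\lambda|_{\cR^I},\qquad
 \phi_{2\lambda}=\phi_\lambda\circ u,\qquad
 \psi_{2\lambda}=\psi_\lambda\circ u .
\end{equation}

\begin{lem}
\label{lem:polydisc}
The morphisms $\phi_\lambda$ and $\psi_\lambda$ are injective. Their images
are increasing, with unions $\Ou$ and $\cJ$, respectively.
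\end{lem}

\begin{proof}
Injectivity is the identity theorem for power series. For $\phi_\lambda$,
note that the $a_\nu$ depend only on $w$ on any polydisc in $|T|$.

Let $(c,r)\le(c',r')$. Set $t=\|c-c'\|/(\lambda r)$ and $t'=r'/r$. Then
$t\le1/2$ and $t'\le1-t$. If we re-expand a series with coefficients
$a_\nu$ with respect to $(c',r')$, the new $\mu$-th coefficient is bounded
by
\[
 \sup_\nu|a_\nu|\prod_{i=1}^n\sum_{k\ge\mu_i}\binom{k}{\mu_i}
 t^{k-\mu_i}(t')^{\mu_i}
 =\sup_\nu|a_\nu|\prod_{i=1}^n\frac{(t')^{\mu_i}}{(1-t)^{\mu_i+1}}
 \le2^n\sup_\nu|a_\nu| .
\]
It is a locally uniformly convergent sum of the $a_\nu$ with locally
constant coefficients. Hence the images are increasing.

Let $f\in\Ou(T)$ and $g\in\cJ(T)$ for a test object $T$ over $[U]$. Take
$W=W_N(T)$. For each of its polydiscs $B_j$, with centre $(x_j,w_j)$,
choose $(c,r)\in\Lambda$ with $\|c-x_j\|\le r_j$ and $3r_j\le r\le4r_j$.
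This defines a morphism $W\to\Lambda_0$. On $B_j$, we set
\[
 a_\nu:=\frac{(\lambda r)^{|\nu|}}{\nu!}(\partial_x^\nu f)(c,w),\qquad
 a'_\nu:=\frac{(\lambda r)^{|\nu|}}{\nu!}(\partial_y^\nu g)(x,w;c).
\]
There is $m$ such that $f$ is bounded by $\delta_T^{-m}$, and $g$ converges
and is bounded by $\delta_T^{-m}$ on $\|y-x\|\le\delta_T^m$. Take $N$ large
in terms of $m$ and $\lambda$. By Lemma \ref{lem:whitney}(ii) and the
Cauchy inequalities, all $a_\nu$ and $a'_\nu$ are bounded by a fixed power
of $\delta_W^{-1}$. Then $f=\phi_\lambda(a)$ and $g=\psi_\lambda(a')$ over
$W$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:jets}]
Apply Lemma \ref{lem:bar} to the images of $\psi_\lambda$ and
$\phi_\lambda$. By \eqref{eq:lambda}, $e$ induces a morphism between the
two spectral sequences, which is $e^*$ on the abutments. On the
$E_1$-terms, it is the restriction
\begin{equation}
\label{eq:E1}
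 \Ext^q_{\Ou}(\Lambda_m;(\Ou)^I,\cV)\longrightarrow
 \Ext^q_{\cR}(\Lambda_m;\cR^I,\cV).
\end{equation}
The passage from $\lambda$ to $2\lambda$ induces the identity on the
abutments and $u^*$ on the $E_1$-terms. We take the direct limit over
$\lambda$, which inverts $u$ in \eqref{eq:E1}. The map \eqref{eq:E1} is
compatible with the restrictions of both sides to
$H^q(\Lambda_m\times I,\cV)$. Therefore it becomes bijective by Proposition
\ref{prop:key}, applied to $\Ou$ and to $\cR$. Hence $e^*$ is bijective.
\end{proof}

\subsection{Scales}
\label{ss:scales}

Let $\Lambda':=\{1,2,\ldots\}$ with the usual order, and set
$\epsilon_k:=\min\{\delta_U,2^{-k}\}$. It is locally directed. For
$\lambda\in\{1,2,4,\ldots\}$, we define over $\Lambda'_0$
\[
 \sigma_\lambda:(\Ou)^I\to\cJ,\qquad
 (a_\nu)\mapsto\sum_\nu a_\nu\Bigl(\frac{2^k(y-x)}{\lambda}\Bigr)^{\nu}.
\]
This is well defined, because $2^k\le\delta_T^{-N}$ on a test object $T$
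over $\Lambda'_0$. It is injective, and
$\sigma_{2\lambda}=\sigma_\lambda\circ u$.

Passing from $k$ to $k'\ge k$ multiplies $a_\nu$ by $2^{-(k'-k)|\nu|}$. So
the images of $(\Ou)^I$ and of $\Ou[I]$ are both increasing. The union of
the first is $\cJ$. Indeed, given $g\in\cJ(T)$, take $W_N(T)$ with $N$
large, and choose $k$ with $r_j/2<2^{-k}\le r_j$ on $B_j$. Then the
functions $(\lambda2^{-k})^{|\nu|}g_\nu$ have a common tempered bound.

Let $\cF\subset\cJ$ be the union of $\sigma_\lambda(\Ou[I])$. It is
independent of $\lambda$, since $\sigma_{2\lambda}=\sigma_\lambda\circ u$,
and since $\sigma_{2\lambda}$ at $k+1$ equals $\sigma_\lambda$ at $k$.

\begin{prop}
\label{prop:scales}
The restriction
$\Ext^q_{\Ou}([U];\cJ,\cV)\to\Ext^q_{\Ou}([U];\cF,\cV)$ is bijective.
\end{prop}

\begin{proof}
Apply Lemma \ref{lem:bar} to $\sigma_\lambda((\Ou)^I)$ and
$\sigma_\lambda(\Ou[I])$, and take the direct limit over $\lambda$. The
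abutments do not change. The map on the $E_1$-terms becomes
\[
 \Ext^q_{\Ou}(\Lambda'_m;(\Ou)^I,\cV)[u^{-1}]\longrightarrow
 H^q(\Lambda'_m\times I,\cV)[u^{-1}].
\]
It is bijective by Proposition \ref{prop:key}.
\end{proof}

\subsection{The complex of scales}
\label{ss:complex}

Fix $z\in X$. For a neighbourhood $U$ of $z$ and $N\in\N$, let $K^m_{U,N}$
be the Banach space of families
\[
 b(k_0,\ldots,k_m;\nu)\in\cO_X(U)\qquad
 (1\le k_0\le\cdots\le k_m,\ \nu\in I)
\]
for which the following norm is finite:
\[
 \|b\|:=\sup\ 2^{\,k_0|\nu|-Nk_m}\,\sup_U|b(k_0,\ldots,k_m;\nu)| .
\]
These spaces form a complex with the differential
\[
 (\mathsf db)(k_0,\ldots,k_{m+1};\nu)
 =\sum_i(-1)^ib(k_0,\ldots,\widehat{k_i},\ldots,k_{m+1};\nu).
\]
We set $K^\bullet:=\varinjlim_{U,N}K^\bullet_{U,N}$.

\begin{lem}
\label{lem:K}
We have $H^m(K^\bullet)=0$ for $m>0$, and
$H^0(K^\bullet)=\bigoplus_{\nu\in I}\cO_{X,z}$.
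\end{lem}

\begin{proof}
A $0$-cocycle is a family $b(\nu)$ independent of $k$ such that
$|b(\nu)|\le C2^{k(N-|\nu|)}$ for all $k$. This forces $b(\nu)=0$ for
$|\nu|>N$. Conversely, every finite family occurs.

For $m>0$, we decompose $K^\bullet_{U,N}$ into the parts with $|\nu|>N$ and
with $|\nu|\le N$. On the first part, the chain map
\[
 (\theta b)(k_0,\ldots,k_m;\nu):=b(k_0+1,\ldots,k_m+1;\nu)
\]
has norm at most $1/2$. So $1-\theta$ is invertible. On the other hand, the
bounded operator
\[
 (hb)(k_0,\ldots,k_{m-1};\nu):=\sum_{i=0}^{m-1}(-1)^i\,
 b(k_0,\ldots,k_i,k_i+1,\ldots,k_{m-1}+1;\nu)
\]
satisfies $\mathsf dh+h\mathsf d=\theta-1$. Hence the first part is
acyclic.

On the second part, set
$(h'b)(k_0,\ldots,k_{m-1};\nu):=b(1,k_0,\ldots,k_{m-1};\nu)$. As
$k_0|\nu|\le Nk_{m-1}$, this maps the second part into
$K^\bullet_{U,2N}$. We have $\mathsf dh'+h'\mathsf d=1$ in positive
degrees. So its cocycles of positive degree are coboundaries in
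$K^\bullet$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:ext}}

By \eqref{eq:stalk} and Propositions \ref{prop:jets} and
\ref{prop:scales}, the stalk at $z$ of the $q$-th cohomology of the right
hand side is
\begin{equation}
\label{eq:final}
 \varinjlim_{U\ni z}\Ext^q_{\Ou}([U];\cF,\cV).
\end{equation}
We use the spectral sequence of $\sigma_1(\Ou[I])$. Its $E_1$-terms are
$H^q(\Lambda'_m\times I,\cV)$. We have $\Lambda'_m\times I=U(\epsilon)$
with $\epsilon(k_0,\ldots,k_m;\nu)=2^{-k_m}$. By Lemma \ref{lem:germ}, only
the row $q=0$ survives in the limit over $U$, and its $m$-th term is
$L_z\otimes\cO_z(\epsilon)$.

An element $a\in\cO_z(\epsilon)$ records the values of a linear form on the
generators $2^{k_0|\nu|}(y-x)^\nu$. The substitution $b=2^{-k_0|\nu|}a$
identifies $\cO_z(\epsilon)$ with $K^m$, and the $E_1$-differential with
$1\otimes\mathsf d$. Hence \eqref{eq:final} is the cohomology of
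$L_z\otimes K^\bullet$. Since $L_z$ is flat, Lemma \ref{lem:K} shows that
it vanishes for $q>0$ and equals $\bigoplus_\nu L_z$ for $q=0$.

Finally, $(L\otimes\cD)_z=\bigoplus_\nu L_z\otimes\partial_x^\nu/\nu!$. The
morphism $f\mapsto l\otimes\partial_x^\nu f/\nu!$ is the composite of $e$
and the $\Ou$-linear morphism $g\mapsto l\otimes g_\nu$. Its cocycle is $l$
in the position $\nu$, and zero elsewhere. So the morphism in the theorem
is bijective on stalks.
\hfill$\square$

\section{Riemann--Hilbert correspondence}

We return to an arbitrary holomorphic submersion $X\to S$. We prove the
main theorem in \S\ref{ss:main}. Coherent modules and algebraic modules are
studied in \S\ref{ss:image} and \S\ref{ss:alg}.

\subsection{Full faithfulness}
\label{ss:main}

\begin{thm}
\label{thm:main}
For every $M\in\Db(\cD^{\op})$, the complex $\DR^{\su}(M)$ is bounded, and
the unit $M\to\Upsilon\DR^{\su}(M)$ is an isomorphism. For any
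$M,M'\in\Db(\cD^{\op})$, we have
\[
 \rhom_{\cD^{\op}}(M,M')\simeq
 R\alpha_*\rhom_{\cR}\bigl(\DR^{\su}(M),\DR^{\su}(M')\bigr).
\]
In particular, $\DR^{\su}:\Db(\cD^{\op})\to\Db(\cR)$ is fully faithful.
\end{thm}

\begin{proof}
Every right $\cD$-module $M$ has the Spencer resolution, of length $n$, by
the induced modules
$(M\otimes_{\cO_X}\bigwedge^k\Theta_{X/S})\otimes_{\cO_X}\cD$. (See
\cite{Sa}. In the relative case as well, its graded complex for the order
filtration is a Koszul complex.) Every $\cO_X$-module has a flat resolution
of length at most $d$, since the stalks of $\cO_X$ are regular of dimension
$d$. The functor $L\mapsto L\otimes\cD$ is exact. Hence $\Db(\cD^{\op})$ is
generated, as a triangulated category, by the modules $L\otimes\cD$ with
$L$ flat. Moreover, $\DR^{\su}$ has cohomological amplitude in $[-n-d,0]$.

For such a generator, $\DR^{\su}(L\otimes\cD)=L\otimes\Ou$, and the unit is
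the morphism of Theorem \ref{thm:ext}. Being an isomorphism is a local
property, so that theorem applies. Hence the unit is an isomorphism for all
$M$. The remaining claims follow by adjunction.
\end{proof}

\subsection{Coherent modules}
\label{ss:image}

We say that $G\in\Db(\cR)$ is \emph{$\Ou$-perfect} if each point of $X$ has
a neighbourhood over which $G$ lies in the smallest triangulated
subcategory that contains $\Ou$ and is stable under direct summands.

\begin{cor}
\label{cor:coh}
The functors $\DR^{\su}$ and $\Upsilon$ are mutually quasi-inverse
equivalences between $\Db_{\coh}(\cD^{\op})$ and the category of
$\Ou$-perfect complexes.
\end{cor}

\begin{proof}
The ring $\cD$ is coherent, and its stalks have finite global dimension. So
a bounded coherent complex is locally perfect over $\cD$, and its image is
$\Ou$-perfect.

Conversely, let $G$ be $\Ou$-perfect, with cohomology in degrees $[a,b]$.
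Set $M:=\Upsilon(G)$. We have $\Upsilon(\Ou)\simeq\cD$, and the counit is
an isomorphism for $\Ou$. Hence $M$ is locally bounded and coherent, and
$\DR^{\su}(M)\simeq G$. Clearly $M$ lies in degrees $\ge a$. On an open set
where $M$ is bounded, consider the truncation morphism
$M\to\tau^{>b+n+d}M$. Its image under $\DR^{\su}$ goes from a complex in
degrees $\le b$ to a complex in degrees $>b$, so it vanishes. By
faithfulness, the truncation morphism vanishes. Hence $M$ lies in degrees
$\le b+n+d$ on all of $X$.
\end{proof}

\subsection{Algebraic modules}
\label{ss:alg}

Let $Z$ be a smooth quasi-projective complex variety, and let $j:Z\to X$ be
an open embedding into a smooth projective variety.

\begin{cor}
\label{cor:alg}
The functor $M\mapsto\DR^{\su}\bigl((Rj_*M)^{\mathrm{an}}\bigr)$ is fully
faithful on the bounded derived category of quasi-coherent right
$\cD_Z$-modules.
\end{cor}

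\begin{proof}
The functor $Rj_*$ is fully faithful. By Theorem \ref{thm:main}, it remains
to see that analytification on $X$ preserves $R\mathrm{Hom}(M,M')$ for
quasi-coherent modules. Resolving $M$ by direct sums of the modules
$\cO_X(-k)\otimes\cD_X$, we are reduced to
$R\Gamma(X,M'(k))\simeq R\Gamma(X^{\mathrm{an}},M'(k)^{\mathrm{an}})$. This
follows from Serre's GAGA theorem. Indeed, $M'$ is the filtered union of
its $\cO_X$-coherent submodules, and both sides commute with filtered
colimits.
\end{proof}

\section{Comparison with enhanced ind-sheaves}

In this section, $S$ is a point. We recover the ordinary, tempered and
enhanced de Rham complexes from $\DR^{\su}$, and we complete the proof of
Theorem \ref{thm:intro2}.

\subsection{Statement}

Let $X_{\mathrm{sa}}$ be the subanalytic site. We regard subanalytic
sheaves as ind-sheaves, as in \cite[\S7]{KS-ind}. The complex
$\cO_X^{\mathrm t}$ is the Dolbeault complex with coefficients in the sheaf
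$\cC_X^{\infty,\mathrm t}$ of tempered $C^\infty$-functions. Let $\PP$ be
the projective line with affine coordinate $\tau$. Set $Y:=X\times\PP$, and
let $q:Y\to X$ be the projection. According to \cite[\S8.2]{DK}, the
enhanced ind-sheaf $\cO_X^{\mathsf E}$ is represented by
\begin{equation}
\label{eq:OE}
 i^!\Bigl[\cO_Y^{\mathrm t}\xrightarrow{\ \partial_\tau-1\ }
 \cO_Y^{\mathrm t}\Bigr][2].
\end{equation}
Here the complex in brackets lies in degrees $0$ and $1$ on the bordered
space $(X\times\C,Y)$, and $i:X\times\R_\infty\to(X\times\C,Y)$ is the
natural morphism. For a right module $M$, the complexes $\DR(M)$,
$\DR^{\mathrm t}(M)$ and $\DR^{\mathsf E}(M)$ are the derived tensor
products of $M$ over $\cD_X$ with $\cO_X$, $\cO_X^{\mathrm t}$ and
$\cO_X^{\mathsf E}$.

On relatively compact subanalytic open sets, $U\mapsto[U]$ preserves
intersections. By the \L ojasiewicz inequality, it takes finite coverings
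to coverings. So it defines a morphism
$\gamma:X_{\su}\to X_{\mathrm{sa}}$.

Let $Y_{\su}^\circ$ be the site of test objects on $Y$ whose members vanish
on $X\times\{\infty\}$. It defines an open subtopos of $Y_{\su}$. The
morphism $\gamma$ for $Y$ restricts to a morphism from $Y_{\su}^\circ$ to
the subanalytic site of $(X\times\C,Y)$.

The functor $(\delta_s)\mapsto(\delta_s\circ q)$ preserves fibre products
and coverings. It has the left adjoint
$q_!(\delta_s)=(\sup_\tau\delta_s(\cdot,\tau))$. So it defines a morphism
of topoi $q:Y_{\su}\to X_{\su}$, and $q^{-1}G$ is the sheaf associated with
$T\mapsto G(q_!T)$.

Let $\cK\subset\Ou_Y$ be the sheaf on $Y_{\su}^\circ$ of functions which
are locally constant multiples of $e^\tau$. For an $\Ou$-perfect complex
$G$, we define
\[
 \Enh(G):=i^!R\gamma_*\bigl(q^{-1}G\otimes_{q^{-1}\Cu}\cK\bigr)[2].
\]
It is regarded as an enhanced ind-sheaf. Its boundedness follows from the
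proof below.

\begin{thm}
\label{thm:compare}
For $M\in\Db_{\coh}(\cD_X^{\op})$, there are natural isomorphisms
\begin{gather*}
 R\alpha_*\DR^{\su}(M)\simeq\DR(M),\qquad
 R\gamma_*\DR^{\su}(M)\simeq\DR^{\mathrm t}(M),\\
 \Enh\DR^{\su}(M)\simeq\DR^{\mathsf E}(M).
\end{gather*}
\end{thm}

\subsection{Proof of Theorem \ref{thm:compare}}

Lemma \ref{lem:germ}, for a family $\epsilon$ with one member, gives
$R\alpha_*\Ou\simeq\cO_X$. By definition,
$\gamma_*\cC=\cC_X^{\infty,\mathrm t}$. So Lemmas \ref{lem:fine} and
\ref{lem:dolbeault}, applied in charts, give
\begin{equation}
\label{eq:Ot}
 R\gamma_*\Ou\simeq\cO_X^{\mathrm t}.
\end{equation}
These isomorphisms respect the action of differential operators. As $M$ is
locally perfect over $\cD_X$, the projection formula gives the first two
isomorphisms. For the third, we need the following lemma.

\begin{lem}
\label{lem:K-exp}
On $Y_{\su}^\circ$, the sheaf $\cK$ is locally free of rank one over
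$q^{-1}\Cu$, and the following sequence is exact:
\[
 0\longrightarrow q^{-1}\Ou_X\otimes_{q^{-1}\Cu}\cK\longrightarrow\Ou_Y
 \xrightarrow{\ \partial_\tau-1\ }\Ou_Y\longrightarrow0 .
\]
\end{lem}

\begin{proof}
We use the products of charts of $X$ with the two standard charts of $\PP$.
Every object of $Y_{\su}^\circ$ is covered by finitely many objects $T$
lying in such charts, and each $T$ is covered by $W=W_N(T)$. On $|T|$, the
function $|\tau|$ is bounded by a power of $\delta_T^{-1}$. So, for large
$N$, each polydisc of $W$ is a product $B_j'\times B_j''$, where $B_j''$ is
a disc of diameter at most $1$ in the coordinate $\tau$. Choose
$\tau_j\in B_j''$.

The functions $e^{\tau-\tau_j}$ define an invertible section of $\Ou_Y$
over $W$. It generates $\cK$ over $\Cu_Y$, and it conjugates
$\partial_\tau-1$ to $\partial_\tau$. Hence it is enough to show that
$\partial_\tau$ is an epimorphism with kernel $q^{-1}\Ou_X$, and that
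$q^{-1}\Cu_X=\Cu_Y$.

A section of $\Ou_Y$ over $T$ is bounded on $B_j'\times B_j''$ by a fixed
power of $r_j^{-1}$. Its integral from $\tau_j$ has the same bound, and is
a primitive over $W$. A section over $W$ killed by $\partial_\tau$ is a
family of functions on the $B_j'$. Such a family is tempered on $W$ if and
only if it is tempered on $q_!W$. Thus
$\Ou_X(q_!W)=(\Ker\partial_\tau)(W)$, and likewise
$\Cu_X(q_!W)=\Cu_Y(W)$. Since objects of the form $W$ cover every object,
we obtain the claims for the associated sheaves.
\end{proof}

The sequence in Lemma \ref{lem:K-exp} is $\cD_X$-linear. Therefore,
\[
 q^{-1}\DR^{\su}(M)\otimes_{q^{-1}\Cu}\cK\simeq
 M\Lotimes_{\cD_X}\Bigl[\Ou_Y\xrightarrow{\ \partial_\tau-1\ }\Ou_Y\Bigr].
\]
We apply $i^!R\gamma_*[2]$. This functor commutes with
$M\Lotimes_{\cD_X}(\cdot)$, because $M$ is locally perfect. By
\eqref{eq:Ot} for $Y$ and by \eqref{eq:OE}, the result is
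$\DR^{\mathsf E}(M)$.
\hfill$\square$

\subsection{Holonomic modules}

Let $\mathsf P_{\hol}(X)$ be the category of $\Ou$-perfect complexes $G$
such that $R\alpha_*G$ is $\R$-constructible. Let
$\mathsf E^b_{\triangle}(\mathrm I\C_X)$ be the category of
$\R$-constructible enhanced ind-sheaves whose pull back by every
holomorphic map from a disc comes from a holonomic complex.

\begin{cor}
\label{cor:hol}
Both functors
\[
 \Db_{\hol}(\cD_X^{\op})\xrightarrow{\ \DR^{\su}\ }\mathsf P_{\hol}(X)
 \xrightarrow{\ \Enh\ }\mathsf E^b_{\triangle}(\mathrm I\C_X)
\]
are equivalences.
\end{cor}

\begin{proof}
A coherent complex $M$ is holonomic if and only if $\DR(M)$ is
$\R$-constructible. One direction is Kashiwara's constructibility theorem.
The other holds because the microsupport of $\DR(M)$ is the characteristic
variety of $M$, and the microsupport of a constructible complex is
isotropic \cite[Theorems 11.3.3 and 8.4.2]{KS}. So the first functor is an
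equivalence by Corollary \ref{cor:coh} and Theorem \ref{thm:compare}.

The composite is $\DR^{\mathsf E}$. It is fully faithful by \cite{DK}, and
its essential image is $\mathsf E^b_{\triangle}(\mathrm I\C_X)$ by
\cite[Theorem 1.1]{Mo-curve}. Hence the second functor is an equivalence.
\end{proof}

\end{document}
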